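\documentclass[11pt]{article}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{mathrsfs}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{Example}{Example}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}

\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\TT{\mathbb{T}}
\def\scH{\mathscr{H}}
\def\Tr{\mathrm{Tr}}
\def\vol{\mathrm{vol}}
\def\ess{\mathrm{ess}}

\title{On Hecke algebras and the type I conjectures for locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every locally compact group of type~I has a cocompact amenable subgroup, as conjectured by Caprace, Kalantar and Monod. For a group $G$ with a compact open subgroup~$K$ it is enough that the $C^*$-completion of the single Hecke algebra $\mathcal{C}_c(K\backslash G/K)$ be of type~I. The subgroup is constructed from the representation at the top of the spectrum of a random walk. We then prove the converse in rank~$1$, which is Nebbia's conjecture: every closed group of automorphisms of a thick locally finite tree that is transitive on the boundary is liminal.
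\end{abstract}

\section*{Introduction}

In this paper we prove that every locally compact group of type~I contains a cocompact amenable subgroup, and that the converse holds for non-amenable totally disconnected hyperbolic groups. This settles a conjecture of Caprace, Kalantar and Monod~\cite{CKM} and a conjecture of Nebbia~\cite{nebbia}. Both results come from theorems about Hecke algebras.

We begin with the model case. Let $G$ be a split simple group of rank $n$ over a non-archimedean local field, with Iwahori subgroup $I$ and Weyl group $W_0$. Then $\scH=\mathcal{C}_c(I\backslash G/I)$ is an affine Hecke algebra, and in the notation of \cite{parkinson} its canonical trace decomposes as
$$
\Tr(h)=\frac{1}{|W_0|q_{w_0}}\int_{\TT^n}\frac{\chi_t(h)}{|c(t)|^2}\,dt+\textrm{integrals over smaller tori}.
$$
This Plancherel Theorem is due to Opdam~\cite{opdam}, and Parkinson~\cite{parkinson} computed every term in ranks $1$ and~$2$. Two facts stand behind it. The first is analytic: the $C^*$-completion $\overline{\scH}$ is of \textit{type~I}, and so the trace decomposes into irreducible characters. The second is structural: a Borel subgroup $P$ is \textit{cocompact and amenable}, and induction from $P$ supplies the principal series characters $\chi_t$, of degree $|I\backslash G/P|=|W_0|$.

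Hecke algebras are defined for every locally compact group with a compact open subgroup, for instance for the automorphism group of any connected locally finite graph or building. One would like to know how far the above harmonic analysis can reach. Caprace, Kalantar and Monod conjectured that the first fact always forces the second, that is, that every second countable locally compact group of type~I has a cocompact amenable subgroup. For discrete groups this follows from Thoma's theorem~\cite{thoma}. In \cite{CKM} the conjecture is proved for hyperbolic groups containing a uniform lattice and, following work of Nebbia~\cite{nebbia} and Houdayer and Raum~\cite{HR}, for closed groups acting minimally on locally finite trees. The closest general result is Monod's theorem~\cite{monod} that every Gelfand pair $(G,K)$ has an Iwasawa decomposition $G=KP$ with $P$ amenable.

We prove the conjecture for all locally compact groups in Theorem~\ref{thm:general}. The main case is Theorem~\ref{thm:hecke}: if a single completed Hecke algebra $\overline{\scH}(G,K)$ is of type~I, then there is a closed amenable subgroup $P$ with $K\backslash G/P$ finite, and
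$$
|K\backslash G/P|\leq\sup\{\dim M\mid M\textrm{ is an irreducible representation of }\overline{\scH}(G,K)\}.
$$
Equality holds in the model case, and for commutative Hecke algebras we recover Monod's theorem (for open $K$). Along the way we show that $L^2(G/P)$ is irreducible for maximal $P$, and we obtain a ratio limit theorem for random walks (Theorem~\ref{thm:main} and Corollary~\ref{cor:ratio}). Together with a theorem of Caprace and Monod, our result shows that under natural hypotheses the only non-positively curved spaces with a cocompact type~I group of isometries are the classical ones (Corollary~\ref{cor:cat0}).

The converse is false in general, since an amenable discrete group need not be of type~I. However Nebbia conjectured that a closed group of automorphisms of a regular tree that is transitive on the boundary is liminal. The weaker statement that it is of type~I is the `type~I conjecture' of \cite{HR}. This was known for algebraic groups (Bernstein~\cite{bernstein}), for the full automorphism group (Ol'shanskii~\cite{olshanskii}), for groups with Tits' independence property (Amann~\cite{amann}), and for groups whose local actions contain alternating groups of large enough degree (Semal~\cite{semal}). We prove it in general in Theorem~\ref{thm:tree}, by showing that all Hecke algebras of such a group satisfy polynomial identities. The two theorems together determine the non-amenable totally disconnected hyperbolic groups of type~I (Corollary~\ref{cor:hyperbolic}). We do not treat the converse in higher rank.

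Let us indicate the method, and the earlier ideas that it uses. For a semisimple group the top of the spectrum of a bi-invariant random walk is described by Harish-Chandra's function $\Xi$, and the normalised translates of $\Xi$ accumulate on $G/P$ (see \cite{furstenberg}, \cite{ABJ}). For discrete groups the analogous construction is the ratio limit boundary of Dor-On~\cite{doron} and Woess~\cite{woess}. We run this picture backwards. The classical ground state transform shows that the positive superharmonic functions at the spectral radius contain a unique minimal $G$-space $Z$, and that a representation at the top of the spectrum embeds in $L^2(Z)$ with a positive reproducing kernel. The type~I hypothesis provides such a representation with a spectral gap. An argument of Grothendieck~\cite{grothendieck} then gives admissibility, Jensen's inequality gives $Z=G/P$, and a version of Kesten's argument~\cite{kesten} shows that $P$ is amenable. For trees we start, as Bernstein does, from the Cartan decomposition. His congruence subgroups are replaced by Willis' subgroups~\cite{willis}, and his dimension count by a theorem of Small, Stafford and Warfield~\cite{SSW}.

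\section{Definitions and setup}

\subsection{Groups and unitary representations}

Let $G$ be a locally compact group with left Haar measure $dy$. The modular function is defined by $\vol(Eg)=\Delta_G(g)\vol(E)$. The left regular representation on $L^2(G)$ is $(\lambda(g)F)(y)=F(g^{-1}y)$, and $C_r^*(G)$ is the norm closure of $\lambda(L^1(G))$. A unitary representation $\pi$ is \textit{tempered} if it factors through $C^*_r(G)$. Equivalently, each function $g\mapsto\langle\pi(g)\xi,\xi\rangle$ is a limit, uniformly on compact sets, of functions $g\mapsto\langle\lambda(g)f,f\rangle$ with $f\in L^2(G;\CC^d)$ and $d\geq1$ (see \cite[Appendix~F]{BHV}).

For a closed subgroup $P$ we write $L^2(G/P)$ for the representation unitarily induced from the trivial representation of~$P$. It can be realised on the $L^2$-space of any quasi-invariant measure on $G/P$. It can also be realised by left translations on functions $\eta$ on $G$ satisfying $\eta(xa)=\delta(a)\eta(x)$ for $a\in P$, where $\delta$ is a certain positive character of~$P$. If $P$ is amenable then $L^2(G/P)$ is tempered \cite[Appendices~F and~G]{BHV}.

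A $C^*$-algebra is of \textit{type~I} if its image in every irreducible representation contains the compact operators, and it is \textit{liminal} if each such image equals the compact operators. Quotients and $C^*$-subalgebras of type~I algebras are of type~I (see \cite[\S IV.1]{blackadar}). A group is of type~I (respectively liminal) if its full $C^*$-algebra is. Thus if $G$ is of type~I then so is $C^*_r(G)$. We write $\|A\|_{\ess}$ for the distance from an operator $A$ to the compact operators.

\subsection{Hecke algebras}

Let $K$ be a compact open subgroup of $G$, and let $p_K$ be its Haar probability measure. The \textit{Hecke algebra} $\scH=\scH(G,K)$ is the convolution algebra spanned by the measures $p_Kgp_K$ with $g\in G$. Note that $p_Kgp_K$ is the unique $K$ bi-invariant probability measure on $KgK$. Normalising $\vol(K)=1$ we identify $\scH$ with $\mathcal{C}_c(K\backslash G/K)$. Its completion is the unital $C^*$-algebra
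$$
\overline{\scH}=\overline{\scH}(G,K)=p_KC_r^*(G)p_K.
$$
If $\pi$ is an irreducible unitary representation of $G$ then the space $\pi^K$ of $K$-fixed vectors is either zero or a topologically irreducible $\scH$-module. The irreducible representations of $\overline{\scH}$ are the nonzero spaces $\pi^K$ with $\pi$ irreducible and tempered.

Define $\Tr:\overline{\scH}\to\CC$ by $\Tr(h)=\langle\lambda(h)1_K,1_K\rangle$, so that $\Tr(h)=h(K)$ if $h$ is a measure. The right translates of $1_K$ span a dense subspace of $L^2(G)^K$, and so $\Tr$ is a faithful state. It is a trace if $G$ is unimodular. For an Iwahori subgroup these are the trace and the completion used in~\cite[\S1.4]{parkinson}.

\subsection{Random walks}

By a \textit{walk} on $(G,K)$ we mean a $K$ bi-invariant probability measure $\mu$ on $G$ such that $\mu$ is invariant under $g\mapsto g^{-1}$, $\mu(K)>0$, and the support of $\mu$ generates~$G$. Walks exist whenever $G$ is $\sigma$-compact. We write $\mu^n$ for the convolution powers. For each $g\in G$ there is $k\geq 1$ with $\mu^k(gK)>0$. A walk is a self-adjoint element of $\overline{\scH}$, and its \textit{spectral radius} is
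$$
\rho=\|\lambda(\mu)\|\in(0,1].
$$

\begin{lemma}\label{lem:radius}
The spectrum of $\mu$ in $\overline{\scH}$ contains $\rho$ and does not contain $-\rho$. For every open subgroup $U$ of $K$ we have $\mu^{2n}(U)^{1/2n}\to\rho$.
\end{lemma}

\begin{proof}
The measure $\mu'=\mu-\mu(K)p_K$ is positive, and so $|\langle\lambda(\mu')F,F\rangle|\leq\langle\lambda(\mu')|F|,|F|\rangle$. Hence the norm $t$ of $\mu'$ belongs to its spectrum. The spectrum of $\mu$ therefore lies in $[\mu(K)-t,\mu(K)+t]$ and contains the right endpoint, which proves the first claim. Since $\Tr$ is faithful we have $\Tr(\mu^{2n})^{1/2n}\to\rho$, and $\mu^{2n}(U)=\Tr(\mu^{2n})/[K:U]$.
\end{proof}

Suppose that $G$ acts on an $L^2$-space by a unitary representation $\pi$ that preserves non-negative functions. If $w\geq0$ is fixed by $U$ then, discarding the contribution of $G\setminus U$ to the integral defining $\pi(\mu^n)$, we obtain
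\begin{align}\label{eq:return}
\langle\pi(\mu)^nw,w\rangle\geq\mu^n(U)\|w\|^2.
\end{align}

\section{Representations at the top of the spectrum}

Throughout this section $G$ is $\sigma$-compact, $K$ is a compact open subgroup, and $\mu$ is a walk on $(G,K)$ with spectral radius~$\rho$.

\subsection{Superharmonic functions}

A right $K$-invariant function $\varphi:G\to[0,\infty)$ is \textit{superharmonic} if
$$
\int_G\varphi(xg)\,d\mu(g)\leq\rho\,\varphi(x)\qquad\textrm{for all $x\in G$}.
$$
The same inequality then holds with $\mu^k$ and $\rho^k$ in place of $\mu$ and~$\rho$. Given $g\in G$, choose $k$ with $\mu^k(gK)>0$ and put $C_g=\rho^k/\mu^k(gK)$. Then we have the Harnack inequality
\begin{align}\label{eq:harnack}
\varphi(xg)\leq C_g\,\varphi(x)\qquad\textrm{for all $x,g\in G$}.
\end{align}
In particular a nonzero superharmonic function is everywhere positive.

Let $Y$ be the set of superharmonic functions with $\varphi(1)=1$, with the topology of pointwise convergence. Since $G/K$ is countable, (\ref{eq:harnack}) and Fatou's Lemma show that $Y$ is compact and metrisable. The group $G$ acts continuously on $Y$ by
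$$
(y\cdot\varphi)(x)=\frac{\varphi(y^{-1}x)}{\varphi(y^{-1})}.
$$
For $g\in G$ define $\kappa_g\in\mathcal{C}(Y)$ by $\kappa_g(\varphi)=\varphi(g)$. These functions are positive and they separate the points of~$Y$. The formula
$$
(\sigma(g)f)(\varphi)=\kappa_g(\varphi)f(g^{-1}\cdot\varphi)
$$
defines a linear action of $G$ on $\mathcal{C}(Y)$, and $\sigma(g)\kappa_x=\kappa_{gx}$. Since $\kappa_k=1$ for $k\in K$, the restriction of $\sigma$ to $K$ is the ordinary action on functions. The function $\kappa_g$ is fixed by the open subgroup $K\cap gKg^{-1}$. For $f\in\mathcal{C}(Y)$ and $\varphi\in Y$ we define a bounded function $f^{\varphi}$ on $G$ by
$$
f^{\varphi}(y)=f(y\cdot\varphi).
$$

An \textit{extremal sequence} is a sequence of non-negative left $K$-invariant unit vectors $F_n\in L^2(G)$ with $\langle\lambda(\mu)F_n,F_n\rangle\to\rho$. For such a sequence $\|\lambda(\mu)F_n-\rho F_n\|\to0$, and so $\langle\lambda(\mu)^kF_n,F_n\rangle\to\rho^k$ for all~$k$. The following lemma says that an extremal sequence is locally almost proportional to $y\mapsto\varphi(y^{-1})$. It is important that this holds for every $\varphi\in Y$.

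\begin{lemma}\label{lem:transform}
Let $(F_n)$ be an extremal sequence. Then
$$
\|\lambda(g)F_n-\kappa_g^{\varphi}F_n\|\to0\qquad\textrm{for all $g\in G$ and all $\varphi\in Y$}.
$$
\end{lemma}

\begin{proof}
Write $r_g(y)=\kappa_g^{\varphi}(y)=\varphi(y^{-1}g)/\varphi(y^{-1})$, and let
$$
E_n(g)=\int_Gr_g(y)^{-1}\big(F_n(g^{-1}y)-r_g(y)F_n(y)\big)^2\,dy.
$$
This depends only on the coset $gK$. Expanding the square and using $r_g(gy)^{-1}=r_{g^{-1}}(y)$ gives
$$
E_n(g)=\int_G\big(r_{g^{-1}}(y)+r_g(y)\big)F_n(y)^2\,dy-2\langle\lambda(g)F_n,F_n\rangle.
$$
Now $\int r_g(y)\,d\mu^k(g)\leq\rho^k$ for all $y$, and $\mu^k$ is symmetric. Hence
$$
\mu^k(gK)E_n(g)\leq\int_GE_n\,d\mu^k\leq2\big(\rho^k-\langle\lambda(\mu)^kF_n,F_n\rangle\big)\to0.
$$
Choosing $k$ with $\mu^k(gK)>0$ we see that $E_n(g)\to0$. The result follows because $r_g\leq C_g$.
\end{proof}

\subsection{Ground states}

A \textit{ground state} is a function $\Xi(g)=\langle\pi(g)\xi,\xi\rangle$, where $\pi$ is a tempered representation and $\xi$ is a unit vector with $\pi(\mu)\xi=\rho\xi$. Such a vector is fixed by~$K$. By Lemma~\ref{lem:radius} some pure state of $C_r^*(G)$ takes the value $\rho$ at~$\mu$, and so there is a ground state for which $\pi$ is irreducible.

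\begin{lemma}\label{lem:ground}
Let $\Xi$ be a ground state. Then $\Xi\in Y$, we have $\Xi(g^{-1})=\Xi(g)$, and there is an extremal sequence $(F_n)$ such that $\langle\lambda(g)F_n,F_n\rangle\to\Xi(g)$ for all $g\in G$.
\end{lemma}

\begin{proof}
Choose $f_n\in L^2(G;\CC^{d_n})$ such that $\psi_n(g)=\langle\lambda(g)f_n,f_n\rangle$ converges to $\Xi(g)$ uniformly on compact sets. Since $\Xi$ is $K$ bi-invariant we may replace $f_n$ by $\lambda(p_K)f_n$, and we may then rescale so that $\|f_n\|=1$. Let $F_n(y)$ be the Euclidean norm of $f_n(y)$, and let $\Psi_n(g)=\langle\lambda(g)F_n,F_n\rangle$. Then $\Psi_n\geq|\psi_n|$. For each $k\geq1$ we have
$$
\int_G\Psi_n\,d\mu^k\leq\rho^k\qquad\textrm{and}\qquad\int_G\mathrm{Re}\,\psi_n\,d\mu^k\to\rho^k,
$$
the latter by dominated convergence. Thus $(F_n)$ is extremal, and the $\mu^k$-integral of the non-negative bi-invariant function $\Psi_n-\mathrm{Re}\,\psi_n$ tends to~$0$. It follows that $\Psi_n(g)\to\mathrm{Re}\,\Xi(g)$ for every~$g$. Therefore $\mathrm{Re}\,\Xi\geq|\Xi|$, and so $\Xi$ is real and non-negative. This gives $\Xi(g^{-1})=\Xi(g)$. Finally $\int\Xi(xg)\,d\mu(g)=\langle\pi(x)\pi(\mu)\xi,\xi\rangle=\rho\,\Xi(x)$, and so $\Xi\in Y$.
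\end{proof}

\begin{prop}\label{prop:measure}
The space $Y$ has a smallest nonempty closed $G$-invariant subset~$Z$. Let $\Xi$ and $(F_n)$ be as in Lemma~\ref{lem:ground}. After passing to a subsequence, there is a probability measure $\nu$ on $Y$ such that
\begin{align}\label{eq:nu}
\int_Yf\,d\nu=\lim_{n\to\infty}\int_Gf(y\cdot\varphi)F_n(y)^2\,dy\qquad\textrm{for all $f\in\mathcal{C}(Y)$ and all $\varphi\in Y$}.
\end{align}
The support of $\nu$ is $Z$, and for all $g\in G$ and $f\in\mathcal{C}(Y)$ we have
\begin{align}\label{eq:conformal}
\int_Yf(g^{-1}\cdot z)\kappa_g(z)^2\,d\nu(z)=\int_Yf\,d\nu\qquad\textrm{and}\qquad\int_Y\kappa_g\,d\nu=\Xi(g).
\end{align}
\end{prop}

\begin{proof}
By compactness we can pass to a subsequence such that (\ref{eq:nu}) holds for $\varphi=\Xi$. Let $\varphi\in Y$ be arbitrary. The functions $f\in\mathcal{C}(Y)$ with $\|(f^{\varphi}-f^{\Xi})F_n\|\to0$ form a closed unital $*$-subalgebra of $\mathcal{C}(Y)$. By Lemma~\ref{lem:transform} it contains every $\kappa_g$, and so it equals $\mathcal{C}(Y)$ by the Stone--Weierstrass Theorem. This proves~(\ref{eq:nu}).

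Using Lemma~\ref{lem:transform} to replace $\kappa_g^{\varphi}F_n$ by $\lambda(g)F_n$, the first integral in (\ref{eq:conformal}) equals
$$
\lim_{n\to\infty}\int_Gf(g^{-1}y\cdot\varphi)F_n(g^{-1}y)^2\,dy=\int_Yf\,d\nu.
$$
In the same way $\int\kappa_g\,d\nu=\lim\langle\lambda(g)F_n,F_n\rangle=\Xi(g)$.

By (\ref{eq:conformal}) the support of $\nu$ is $G$-invariant, and by (\ref{eq:nu}) it is contained in the closure of every orbit $G\cdot\varphi$. Hence it is the smallest nonempty closed invariant subset of~$Y$.
\end{proof}

By (\ref{eq:conformal}) the action $\sigma$ defines a unitary representation of $G$ on $L^2(Z,\nu)$, and
$$
\langle\kappa_g,\kappa_y\rangle=\langle\sigma(y^{-1}g)1,1\rangle=\Xi(y^{-1}g).
$$
Let $X$ be the closure of the orbit $G\cdot\Xi$ in $Y$, so that $Z\subseteq X$. Let $V\subseteq\mathcal{C}(X)$ be the linear span of the restrictions of the functions $\kappa_g$. Since $\kappa_g(y\cdot\Xi)=\Xi(y^{-1}g)/\Xi(y)$, we obtain the reproducing formula
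\begin{align}\label{eq:reproducing}
v(y\cdot\Xi)=\frac{1}{\Xi(y)}\int_Zv\,\kappa_y\,d\nu\qquad\textrm{for all $v\in V$ and $y\in G$}.
\end{align}
Note that $\Xi(y)^{-1}\kappa_y\,d\nu$ is a probability measure. By (\ref{eq:reproducing}) the map $V\to L^2(Z,\nu)$ is injective. We write $\overline{V}$ for the closure of its image. If $\xi$ is a cyclic vector of $\pi$ then $\pi(g)\xi\mapsto\kappa_g$ extends to a unitary equivalence between $\pi$ and~$\overline{V}$.

\subsection{A construction of the principal series}

We now show that a spectral gap forces $Z$ to be a homogeneous space with amenable stabilisers. In the next two lemmas $\Xi$ is a ground state, and $\nu$, $X$ and $V$ are as above.

\begin{lemma}\label{lem:admissible}
Let $A$ be the restriction of $\sigma(\mu)$ to $\overline{V}$, and suppose that $\|A\|_{\ess}<\rho$. Then for every open subgroup $U$ of $K$ the space $\overline{V}{}^{U}$ is finite dimensional and equal to $V^U$.
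\end{lemma}

\begin{proof}
Every element of $V$ has a finite $U$-orbit. Hence $V^U=\sigma(p_U)V$, and this space is dense in $\overline{V}{}^U$. It suffices to show that $V^U$ is finite dimensional.

By Lemma~\ref{lem:radius} there is an even integer $m$ with $\|A^m\|_{\ess}<\mu^m(U)$. Choose $\theta$ strictly between these two numbers. By density there are orthonormal vectors $v_1,\ldots,v_r\in V^U$ such that the orthogonal projection $Q$ onto their span satisfies $\|A^m(1-Q)w\|\leq\theta\|w\|$ for all $w\in\overline{V}{}^U$. If $w\in V^U$ is non-negative then (\ref{eq:return}) gives
$$
\mu^m(U)\|w\|^2\leq\langle A^mw,w\rangle\leq\big(\theta\|w\|+\|Qw\|\big)\|w\|,
$$
and so $\|w\|\leq C\|Qw\|$, where $C=(\mu^m(U)-\theta)^{-1}$.

We apply this to the non-negative functions $w_y=\Xi(y)^{-1}\sigma(p_U)\kappa_y\in V^U$. By (\ref{eq:reproducing}) we have $\langle v,w_y\rangle=v(y\cdot\Xi)$ for all $v\in V^U$. Let $e_1,\ldots,e_N\in V^U$ be orthonormal. Bessel's inequality gives
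$$
\sum_{j=1}^N|e_j(y\cdot\Xi)|^2\leq\|w_y\|^2\leq C^2\|Qw_y\|^2=C^2\sum_{i=1}^r|v_i(y\cdot\Xi)|^2\qquad\textrm{for all $y\in G$}.
$$
By continuity $\sum|e_j|^2\leq C^2\sum|v_i|^2$ on $X$, and hence on~$Z$. Integrating against $\nu$ gives $N\leq C^2r$.
\end{proof}

\begin{lemma}\label{lem:homogeneous}
Under the hypothesis of Lemma~\ref{lem:admissible} we have $\overline{V}=L^2(Z,\nu)$, the group $K$ has exactly $\dim V^K$ orbits on $Z$, and $G$ is transitive on~$Z$.
\end{lemma}

\begin{proof}
Let $v\in V$ be real valued, and let $U$ be an open subgroup of $K$ fixing~$v$. Then $U$ fixes $v^2$, and so it fixes the orthogonal projection $u$ of $v^2$ onto $\overline{V}$. By Lemma~\ref{lem:admissible} we have $u\in V$. Since $\kappa_y\in V$, formula (\ref{eq:reproducing}) and Jensen's inequality give
$$
u(y\cdot\Xi)=\frac{1}{\Xi(y)}\int_Zv^2\kappa_y\,d\nu\geq\bigg(\frac{1}{\Xi(y)}\int_Zv\,\kappa_y\,d\nu\bigg)^2=v(y\cdot\Xi)^2.
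$$
Thus $u\geq v^2$ on $X$, and hence on~$Z$. On the other hand $\int u\,d\nu=\int v^2\,d\nu$, because $1\in V$. Since $\nu$ has support $Z$ we conclude that $u=v^2$ on~$Z$.

The space $V$ is spanned by real functions, and so by polarisation its restriction to $Z$ is a unital $*$-subalgebra of $\mathcal{C}(Z)$. This subalgebra separates points, and so it is uniformly dense. Therefore $\overline{V}=L^2(Z,\nu)$, and averaging over $K$ shows that $\mathcal{C}(K\backslash Z)=\mathcal{C}(Z)^K$ is the finite dimensional space $V^K$. Hence $K$ has $\dim V^K$ orbits on~$Z$. These finitely many orbits are closed, and so every $G$-orbit in $Z$ is closed. By the minimality of $Z$ there is only one $G$-orbit.
\end{proof}

\begin{lemma}\label{lem:amenable}
Suppose that $K$ has finitely many orbits on~$Z$. Then the stabiliser $P$ of any point $z\in Z$ is amenable.
\end{lemma}

\begin{proof}
Let $da$ be a left Haar measure on $P$, and let $\chi(a)=\Delta_G(a)/\Delta_P(a)$ for $a\in P$. Let $U$ be an open subgroup of $K$. Comparing the volume of $Ua$ in $G$ with the volume of $(U\cap P)a$ in $P$, we see that there is a constant $c_U>0$ such that
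\begin{align}\label{eq:restrict}
\int_{UP}f(y)\,dy=c_U\int_Pf(a)\chi(a)\,da\qquad\textrm{for all left $U$-invariant $f\geq0$}.
\end{align}
Let $(F_n)$ and $\nu$ be as in Proposition~\ref{prop:measure}, and define $u_n\in L^2(P)$ by $u_n(a)=\chi(a)^{1/2}F_n(a)$. The set $K\cdot z$ is open and closed in $Z$, and so (\ref{eq:nu}) with $\varphi=z$ gives
$$
c_K\|u_n\|^2=\int_{KP}F_n(y)^2\,dy\to\nu(K\cdot z)>0.
$$

Let $b\in P$. The functions $\lambda(b)F_n-\kappa_b^{z}F_n$ tend to $0$ in $L^2(G)$ by Lemma~\ref{lem:transform}, and they are left invariant under $U=K\cap bKb^{-1}$. Moreover $\kappa_b^z(a)=z(b)$ for all $a\in P$. Writing $\lambda_P$ for the left regular representation of $P$, we deduce from (\ref{eq:restrict}) that
$$
\|\chi(b)^{1/2}\lambda_P(b)u_n-z(b)u_n\|\to0.
$$
Since $\lambda_P(b)$ is unitary and $\|u_n\|$ has a positive limit, it follows that $z(b)=\chi(b)^{1/2}$. Hence $\|\lambda_P(b)u_n-u_n\|\to0$ for every $b\in P$. Any weak-$*$ cluster point of the probability densities $u_n^2/\|u_n\|^2$ is therefore a left invariant mean on $L^{\infty}(P)$.
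\end{proof}

We can now characterise the existence of a cocompact amenable subgroup in terms of the Hecke algebra.

\begin{thm}\label{thm:main}
The following conditions are equivalent.
\begin{enumerate}
\item[(1)] The group $G$ has a closed cocompact amenable subgroup.
\item[(2)] The element $\mu$ has norm $\rho$ in some finite dimensional representation of $\overline{\scH}$.
\item[(3)] There is a tempered representation $\pi$ of $G$ with $\|\pi(\mu)\|_{\ess}<\|\pi(\mu)\|=\rho$.
\end{enumerate}
If they hold then $Z\cong G/P$ with $P$ amenable, and every closed cocompact amenable subgroup of $G$ is contained in a conjugate of~$P$. Moreover there is exactly one ground state, and the representation that it generates is irreducible and equivalent to $L^2(G/P)$.
\end{thm}

\begin{proof}
(a) Suppose that $P_1$ is a closed cocompact amenable subgroup, and let $\pi_1=L^2(G/P_1)$. Then $\pi_1$ is tempered and $\pi_1^K$ has finite dimension $|K\backslash G/P_1|$. By (\ref{eq:return}) and Lemma~\ref{lem:radius} we have $\|\pi_1(\mu)\|\geq\rho$, and so (1) implies~(2). In (2) we may take the representation to be irreducible, and so of the form $\pi^K$. Then $\pi(\mu)$ has finite rank, and thus (2) implies~(3).

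(b) Suppose that (3) holds. By Lemma~\ref{lem:radius} the number $\rho$ lies in the spectrum of $\pi(\mu)$, and it is an eigenvalue because it exceeds the essential norm. Let $\xi$ be a unit eigenvector, and let $\Xi$ be the corresponding ground state. The subrepresentation generated by $\xi$ is equivalent to $\overline{V}$, and so the hypothesis of Lemma~\ref{lem:admissible} holds. By Lemmas~\ref{lem:homogeneous} and~\ref{lem:amenable} the group $G$ is transitive on $Z$, the stabiliser $P$ of a point is amenable, and $K\backslash G/P$ is finite. Thus (1) holds, $Z\cong G/P$, and $\overline{V}=L^2(Z,\nu)$ is equivalent to $L^2(G/P)$.

(c) Let $\Xi'$ be any ground state, and let $\nu'$ be a measure associated to it by Proposition~\ref{prop:measure}. Both $\nu$ and $\nu'$ are $K$-invariant with support $Z$, and $Z$ is a finite union of open $K$-orbits. Hence $\nu'=f\nu$ with $f$ constant on each $K$-orbit. Both measures satisfy the first formula in (\ref{eq:conformal}), and so $f$ is $G$-invariant. Thus $\nu'=\nu$, and the second formula in (\ref{eq:conformal}) gives $\Xi'=\Xi$. Since some ground state generates an irreducible representation, $L^2(G/P)$ is irreducible.

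(d) Finally let $P_1$ and $\pi_1$ be as in~(a). By the Perron--Frobenius Theorem there is a nonzero $\eta\geq0$ in $\pi_1^K$ with $\pi_1(\mu)\eta=\rho\eta$. Regard $\eta$ as a function on $G$ with $\eta(kxa)=\delta(a)\eta(x)$ for $k\in K$ and $a\in P_1$. Then $x\mapsto\eta(x^{-1})$ is superharmonic, and a multiple of it is a point $\varphi\in Y$ fixed by~$P_1$. The orbit $G\cdot\varphi$ is compact, and so it contains~$Z$. Hence $\varphi\in Z$, and $P_1$ is contained in a conjugate of~$P$.
\end{proof}

The uniqueness of the ground state gives a ratio limit theorem. For amenable discrete groups this is a theorem of Avez~\cite{avez}. For walks on the chambers of $\tilde{A}_2$ buildings, compare the local limit theorem of Parkinson and Schapira~\cite{PS}, which is derived from the explicit Plancherel formula.

\begin{cor}\label{cor:ratio}
Suppose that $G$ is unimodular and has a closed cocompact amenable subgroup, and let $\Xi$ be the ground state. Then
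$$
\lim_{n\to\infty}\frac{\mu^n(gK)}{\mu^n(K)}=\Xi(g)\qquad\textrm{for all $g\in G$}.
$$
\end{cor}

\begin{proof}
Let $B\in\overline{\scH}$ be the positive part of the self-adjoint element~$\mu$. By Lemma~\ref{lem:radius} there is $\rho'<\rho$ with $\|\mu^n-B^n\|\leq\rho'^{\,n}$, while $\Tr(B^n)^{1/n}\to\rho$ because $\Tr$ is faithful. Hence the functionals $\omega_n(h)=\Tr(h\mu^n)/\Tr(\mu^n)$ differ by $o(1)$ in norm from the states $h\mapsto\Tr(hB^n)/\Tr(B^n)$. The value of these states at $\mu$ is $\Tr(B^{n+1})/\Tr(B^n)$, which tends to~$\rho$. So if $\omega$ is a weak-$*$ cluster point of $(\omega_n)$ then $g\mapsto\omega(p_Kgp_K)$ is a ground state, and therefore equals~$\Xi$. Since $\omega_n(p_Kg^{-1}p_K)=\mu^n(gK)/\mu^n(K)$, the result follows.
\end{proof}

\subsection{Examples}

We illustrate the construction in two familiar cases.

\begin{Example}\label{ex:tree}
Let $G$ be the automorphism group of the $(q+1)$-regular tree, with $q\geq2$, and let $K$ be the stabiliser of a vertex~$o$. Let $\mu$ be the walk that stays put with probability $\frac12$ and otherwise moves to a uniformly chosen neighbour. Then
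$$
\rho=\frac12+\frac{\sqrt{q}}{q+1}\qquad\textrm{and}\qquad\Xi(g)=\bigg(1+\frac{q-1}{q+1}\,n\bigg)q^{-n/2},\qquad\textrm{where $n=d(o,go)$}.
$$
If $yo$ converges to an end $\omega$ then $y\cdot\Xi$ converges to the function $g\mapsto q^{-\beta_{\omega}(go)/2}$, where $\beta_{\omega}$ is the Busemann function of $\omega$ vanishing at~$o$. Thus $X$ is the end compactification of the vertex set, $Z$ is the space of ends, and $P$ is the stabiliser of an end.
\end{Example}

\begin{Example}\label{ex:affine}
Let $G$ be a split simple group over a non-archimedean local field, and let $K=I$ be an Iwahori subgroup. Then $P$ is a Borel subgroup, and $L^2(G/P)^I$ is the principal series module $M(t)$ of the affine Hecke algebra with $t=1$. Theorem~\ref{thm:main} shows that this module is irreducible, in agreement with Kato's criterion~\cite{kato}, and that it is the only irreducible representation of $\overline{\scH}$ in which a walk attains its norm. Its dimension is $|W_0|$, which is the largest dimension of an irreducible $\scH$-module (see \cite[\S2.1]{parkinson}).
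\end{Example}

\section{The type I conjectures}

In this section we prove the two conjectures stated in the introduction. For the first we verify condition~(3) of Theorem~\ref{thm:main}, and then reduce the general case to that of groups with a compact open subgroup. The proof of the second is independent of Section~2.

\subsection{Groups with a compact open subgroup}

\begin{thm}\label{thm:hecke}
Let $G$ be a locally compact group with a compact open subgroup $K$, and suppose that $\overline{\scH}(G,K)$ is of type~I. Then $G$ has a closed amenable subgroup $P$ such that $K\backslash G/P$ is finite. If all irreducible representations of $\overline{\scH}(G,K)$ have dimension at most $N$, then $P$ can be chosen with $|K\backslash G/P|\leq N$.
\end{thm}

\begin{proof}
\textit{Step 1: The $\sigma$-compact case.} Choose a walk~$\mu$. Consider the closed two-sided ideals $J$ of $\overline{\scH}$ such that the image of $\mu$ in $\overline{\scH}/J$ has norm~$\rho$. This norm is the distance from $\mu$ to $J$, and so the closure of the union of a chain of such ideals is again such an ideal. By Zorn's Lemma there is a maximal one, say~$J$.

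There is an irreducible representation of $\overline{\scH}/J$ in which $\mu$ has norm~$\rho$. It is of the form $\pi^K$ with $\pi$ irreducible and tempered. Let $J'$ be the ideal of all elements of $\overline{\scH}$ that act on $\pi^K$ by compact operators. Since $\overline{\scH}$ is of type~I, the ideal $J'$ strictly contains~$J$. By maximality the distance from $\mu$ to $J'$ is less than $\rho$, and so $\|\pi(\mu)\|_{\ess}<\rho$. Theorem~\ref{thm:main} now gives a closed cocompact amenable subgroup $P$ such that $L^2(G/P)^K$ is an irreducible representation of $\overline{\scH}$. Its dimension is $|K\backslash G/P|$, and both claims follow.

\smallskip

\noindent\textit{Step 2: The general case.} Let $\mathcal{O}$ be the directed set of open $\sigma$-compact subgroups of $G$ containing~$K$. For $H\in\mathcal{O}$ the algebra $\overline{\scH}(H,K)$ is a $C^*$-subalgebra of $\overline{\scH}(G,K)$. It is therefore of type~I, and it inherits any bound on the dimensions of irreducible representations. Let $P_H$ be the subgroup of $H$ found in Step~1, and let $d(H)=|K\backslash H/P_H|$.

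Let $H\subseteq H'$ be in $\mathcal{O}$. The $H$-orbits in $H'/P_{H'}$ are open, and hence compact, and so $H\cap P_{H'}$ is a cocompact amenable subgroup of~$H$. By Theorem~\ref{thm:main}, after conjugating $P_{H'}$ by an element of $H$ we have $H\cap P_{H'}\subseteq P_H$. There are then natural maps
$$
K\backslash H/P_H\twoheadleftarrow K\backslash H/(H\cap P_{H'})\hookrightarrow K\backslash H'/P_{H'}.
$$
Thus $d(H)\leq d(H')$, and in the case of equality both maps are bijective. Every countable subset of $\mathcal{O}$ has an upper bound in $\mathcal{O}$, and so $d$ attains a maximum at some $H_0$. Choose a set $F$ with $|F|=d(H_0)$ and $H_0=KFP_{H_0}$. By the above we may choose the groups $P_H$ within their conjugacy classes so that $H=KFP_H$ for all $H\supseteq H_0$.

Fix an ultrafilter on $\mathcal{O}$ containing all final segments, and take all limits along it. Let $P$ be the closure of the group of all limits of convergent families $(a_H)$ with $a_H\in P_H$. Since $KF$ is compact we have $G=KFP$. Now fix $H\in\mathcal{O}$. For each $H'\supseteq H$ the group $H\cap P_{H'}$ fixes a point $z_{H'}$ of the compact space $H/P_H$. As $H$ is open, $H\cap P$ fixes $\lim z_{H'}$, and so $H\cap P$ is amenable. Thus $P$ is a directed union of open amenable subgroups, and hence is amenable.
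\end{proof}

\begin{remark}
(a) The bound is attained in Example~\ref{ex:affine}. If $\scH(G,K)$ is commutative then it gives $G=KP$, which is the theorem of \cite{monod} for open~$K$.

(b) It is not enough to assume that the regular representation generates a type~I von Neumann algebra. Let $\Gamma$ be a discrete non-abelian free subgroup of $SL_2(\QQ_p)$, acting on the additive group $M$ of $2\times2$ matrices over $\QQ_p$ by left multiplication, and let $G=M\rtimes\Gamma$. The von Neumann algebra of $G$ is $L^{\infty}(\widehat{M})\rtimes\Gamma$. This is of type~I, because $\Gamma$ acts freely and properly on the conull set of invertible matrices in $\widehat{M}\cong M$. However $G$ has the quotient $\Gamma$, and so it has no cocompact amenable subgroup.
\end{remark}

\subsection{General locally compact groups}

\begin{thm}\label{thm:general}
Let $G$ be a locally compact group such that $C_r^*(G)$ is of type~I (for example, any group of type~I). Then $G$ has a closed cocompact amenable subgroup.
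\end{thm}

\begin{proof}
Let $R$ be the largest closed amenable normal subgroup of~$G$. By a theorem of Burger and Monod \cite[Theorem~3.3.3]{BM}, the group $G/R$ has an open subgroup of finite index of the form $S\times D$, where $S$ is a connected semisimple Lie group with trivial centre and $D$ is totally disconnected. Since $R$ is amenable, $C^*_r(G/R)$ is a quotient of $C^*_r(G)$, and since $S\times D$ is open, $C^*_r(S\times D)=C^*_r(S)\otimes C^*_r(D)$ is a subalgebra of $C^*_r(G/R)$. So this tensor product is of type~I.

Let $\pi'$ and $\pi$ be irreducible tempered representations of $S$ and $D$ respectively. The image of $\pi'\otimes\pi$ contains $e'\otimes e$ for all rank one projections $e'$ and~$e$. Applying a vector state to the first factor shows that $\pi(C^*_r(D))$ contains~$e$. Hence $C_r^*(D)$ is of type~I. By van Dantzig's Theorem $D$ has a compact open subgroup $K$, and the subalgebra $\overline{\scH}(D,K)$ is of type~I. Theorem~\ref{thm:hecke} gives a closed cocompact amenable subgroup $P_D$ of~$D$. By the Iwasawa decomposition $S$ has a closed cocompact soluble subgroup~$P_S$. The preimage of $P_S\times P_D$ in $G$ is closed, cocompact and amenable.
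\end{proof}

\begin{cor}\label{cor:cat0}
Let $\mathcal{X}$ be a proper geodesically complete $\mathrm{CAT}(0)$ space whose isometry group fixes no point at infinity. If a locally compact group of type~I acts continuously and cocompactly on $\mathcal{X}$ by isometries, then $\mathcal{X}$ is a product of flats, symmetric spaces, Bruhat--Tits buildings and biregular trees.
\end{cor}

\begin{proof}
Caprace and Monod \cite{CM} prove this statement with `amenable' in place of `of type~I'. Apply their theorem to the subgroup given by Theorem~\ref{thm:general}.
\end{proof}

\subsection{The rank 1 groups}

A tree is \textit{thick} if every vertex has degree at least~$3$. We use the following three results.
\begin{enumerate}
\item[(i)] If a closed non-compact group of automorphisms of a thick locally finite tree is transitive on the boundary, then the stabiliser of each vertex is transitive on every sphere about that vertex (Burger and Mozes \cite[Lemma~3.1.1]{BMoz}).
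\item[(ii)] Let $a$ be an element of a totally disconnected locally compact group. Every compact open subgroup contains an open subgroup $L$ with $L=L_-L_+$, where $L_{\pm}=\bigcap_{i\geq0}a^{\pm i}La^{\mp i}$ (Willis \cite[Lemma~1]{willis}).
\item[(iii)] A finitely generated algebra over a field with Gelfand--Kirillov dimension at most $1$ satisfies a polynomial identity (Small, Stafford and Warfield \cite{SSW}).
\end{enumerate}

\begin{thm}\label{thm:tree}
Let $G$ be a totally disconnected locally compact group acting continuously and properly on a thick locally finite tree, and transitively on its boundary. Then for every compact open subgroup $U$ the algebra $\scH(G,U)$ satisfies a polynomial identity, and there is a constant $N_U$ such that
$$
\dim\pi^U\leq N_U\qquad\textrm{for all irreducible unitary representations $\pi$ of $G$}.
$$
In particular $G$ is liminal.
\end{thm}

\begin{proof}
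If $G$ is compact then its Hecke algebras are finite dimensional, and so we assume that $G$ is not compact. Let $K$ be the stabiliser of a vertex~$o$. Shrinking $U$ enlarges both $\scH(G,U)$ and $\pi^U$, and so we may assume that $U$ is an open normal subgroup of~$K$.

\smallskip

\noindent\textit{Step 1: The Cartan decomposition.} Let $o=x_0,x_1,x_2,x_3$ be a geodesic path. By (i) the orbit $Go$ consists either of all vertices, or of the vertices at even distance from~$o$. Put $e=1$ in the first case and $e=2$ in the second. By (i) there is $a\in G$ with $ax_0=x_e$ and $ax_1=x_{e+1}$. Then $a$ is a translation of length $e$ whose axis contains~$o$. Using (i) once more we obtain
\begin{align}\label{eq:cartan}
G=\bigsqcup_{n\geq0}Ka^nK,\qquad\textrm{where}\qquad Ka^nK=\{g\in G\mid d(o,go)=en\}.
\end{align}

\noindent\textit{Step 2: A finitely generated algebra containing $\scH(G,U)$.} By (ii) there is an open subgroup $L=L_-L_+$ of~$U$. We have $a^nL_-a^{-n}\subseteq L$ for $n\geq0$, and $a^{-1}L_+a\subseteq L$. Hence $a^nLa\subseteq La^{n+1}L$, and so $(p_La^np_L)(p_Lap_L)$ is an $L$ bi-invariant probability measure on $La^{n+1}L$. Writing $T=p_Lap_L$, it follows that
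$$
T^n=p_La^np_L\qquad\textrm{for all $n\geq0$}.
$$
Let $\mathscr{R}$ be the unital subalgebra of $\scH(G,L)$ generated by $T$ and the finitely many elements $kp_U=p_Uk$ with $k\in K$. Since $p_Up_L=p_Lp_U=p_U$ we have
$$
p_Uka^nk'p_U=(kp_U)\,T^n\,(k'p_U)\qquad\textrm{for all $k,k'\in K$ and $n\geq0$},
$$
and so $\scH(G,U)\subseteq\mathscr{R}$ by~(\ref{eq:cartan}).

\smallskip

\noindent\textit{Step 3: Linear growth.} A product of at most $n$ of the generators of $\mathscr{R}$ is an $L$ bi-invariant measure supported on $\{g\mid d(o,go)\leq en\}$. By (\ref{eq:cartan}) this set is a union of $n+1$ double cosets of $K$, and hence of at most $(n+1)[K:L]^2$ double cosets of~$L$. So these products span a space of dimension at most $(n+1)[K:L]^2$, and $\mathscr{R}$ has Gelfand--Kirillov dimension at most~$1$. By (iii) the algebra $\mathscr{R}$, and hence also $\scH(G,U)$, satisfies a polynomial identity. We may take this identity to be multilinear, say of degree~$m$.

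\smallskip

\noindent\textit{Step 4: The representations.} Let $\pi$ be an irreducible unitary representation. The image of $\scH(G,U)$ is weakly dense in the algebra of all bounded operators on $\pi^U$. Taking limits in one variable at a time shows that the latter algebra satisfies the same identity. The algebra of $d\times d$ matrices satisfies no identity of degree less than $2d$, and so $\dim\pi^U\leq m/2$. Thus every element of every $\scH(G,U)$ acts in $\pi$ with finite rank. The union of these algebras is dense in $L^1(G)$, and so $G$ is liminal.
\end{proof}

The theorem applies, for example, to the complete Kac--Moody groups of rank $2$ over finite fields, viewed as closed groups of automorphisms of their trees.

Recall that a locally compact group is \textit{hyperbolic} if it is Gromov hyperbolic for the word metric of some compact generating set.

\begin{cor}\label{cor:hyperbolic}
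Let $G$ be a non-amenable totally disconnected hyperbolic locally compact group. The following conditions are equivalent.
\begin{enumerate}
\item[(1)] The group $G$ is liminal.
\item[(2)] The group $G$ is of type~I.
\item[(3)] The algebra $\overline{\scH}(G,K)$ is of type~I for some compact open subgroup~$K$.
\item[(4)] The group $G$ has a closed cocompact amenable subgroup.
\item[(5)] The group $G$ acts continuously and properly on a thick locally finite tree, and transitively on its boundary.
\end{enumerate}
\end{cor}

\begin{proof}
Clearly (1) implies (2) and (2) implies (3). Theorem~\ref{thm:hecke} shows that (3) implies (4), and Theorem~\ref{thm:tree} shows that (5) implies~(1). Suppose that (4) holds. By \cite[Theorem~D]{CCMT} the quotient of $G$ by a compact normal subgroup is either an open subgroup of the isometry group of a rank one symmetric space, or a closed group of automorphisms of a locally finite biregular tree that is $2$-transitive on the (infinite) boundary. The first case is impossible because $G$ is totally disconnected. In the second case we obtain (5) after erasing any vertices of degree~$2$.
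\end{proof}

\end{document}
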